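\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}

\newtheoremstyle{restate}{}{}{\itshape}{}{\bfseries}{~(restated).}{.5em}{\thmnote{#3}}
\theoremstyle{restate}
\newtheorem*{restate}{}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\Pat}{P\v{a}tra\c{s}cu}
\allowdisplaybreaks

\title{Optimal Succinct Data Structures for \\ Branching Programs via Regeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
Fix a directed acyclic graph of size $N$, such as the state graph of a streaming algorithm.
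We show that any source-to-sink path can be stored within one bit of the optimal space, so that its edges can be looked up by any monotone key with $O(1+\log N/\log w)$ probes to $w$-bit cells when $w\geq(\log\log N)^3$, or with $O(\log N(\log\log N)^2)$ \emph{bit} probes.
The previous general method, due to \Pat~\cite{Pat08}, reads $\Theta(\log N)$ cells of $\Theta(\log N)$ bits.

In particular, for \emph{every} streaming algorithm with $(\log n)^{2-\Omega(1)}$ bits of memory, an $n$-bit input can be stored in $n+1$ bits so that the state after any prefix is recovered with $O(\log n/\log\log n)$ probes to $\Theta(\log n)$-bit cells.
This bound is optimal. Yu~\cite{Yu19} obtained it for the algorithm that counts ones.
We also prove a tight tradeoff between redundancy and query time for streaming algorithms, over a wide range of parameters.

The main tool is a structure theorem for arbitrary Markov chains.
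If a stochastic matrix with $V$ states has entries at most $1/M$, then a polylogarithmic power of it is close to a matrix whose nonnegative rank is $V/M$ up to polylogarithmic factors.
\end{abstract}

\section{Introduction}

Fix a directed acyclic graph $G$ with a source $s$ and a sink $z$.
Parallel edges are allowed, and $G$ has \emph{size} $N$ if it has at most $N$ vertices and at most $N$ edges.
Let $Z$ be the number of paths from $s$ to $z$.
A \emph{cut} is a set of vertices that contains $z$, does not contain $s$, and has no outgoing edge.
In the \emph{succinct path problem}, the input is one of the $Z$ paths, to be stored in close to $\log Z$ bits.
A query specifies a cut, and asks for the unique edge on which the path enters it.
The graph is part of the problem definition, and is known to the query algorithm.

Many problems have this form.
A streaming algorithm defines a layered graph, or read-once branching program, whose paths are the inputs.
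Cutting it before layer $i$ asks for the $i$-th input symbol and the state after reading it.
If the algorithm counts ones, this is the \emph{rank} query, and cutting according to the value of the counter gives the \emph{select} query.
Other examples are prefix products in a finite group, walks in an arbitrary graph, integer partitions, and solutions of a knapsack constraint with small weights.
In each case, enumerative coding~\cite{Cov73} achieves $\lceil\log Z\rceil$ bits, but a query may have to read the whole encoding.

Rank is the best understood instance.
Following a long line of work (e.g., \cite{Jac89,RRR02}), \Pat~\cite{Pat08} showed that constant redundancy is compatible with $O(\log n)$ query time.
\Pat{} and Viola~\cite{PV10} proved that $t$ probes to $w$-bit cells force redundancy $n/w^{O(t)}$.
For $w=\Theta(\log n)$, constant redundancy therefore costs $\Omega(\log n/\log\log n)$ probes.
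Yu~\cite{Yu19} matched this lower bound, by writing the joint distribution of several prefix sums as an approximate mixture of a few product distributions.
His proof rests on polynomial approximations of binomial coefficients, and he left select and sparse arrays open.
Liang and Zhou~\cite{LZ25} later gave optimal bounds for polynomially sparse arrays, for query times up to $\log^{0.99}n$.

Much less is known for other graphs.
Viola, Weinstein and Yu~\cite{VWY20}, building on~\cite{DPT10}, store walks with constant query time when the underlying graph has constant size.
They rely on fast mixing, and observe that a long cycle already encodes rank.
For a general graph, the best method we know of is still \Pat's.
On paths of length $n$, it reads $\Theta(\log N)$ bits at each of $\log n$ levels.

We show that the optimal bound for rank holds for all graphs.
\begin{theorem}[informal]\label{thm_main}
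	A path in any directed acyclic graph of size $N$ can be stored in $\lceil\log Z\rceil+1$ bits, so that every query takes
	\[
		O\left(1+\frac{\log N}{\log w}\right)
	\]
	probes, provided that $w\geq(\log\log N)^3$.
	For $w=1$, every query takes $O(\log N(\log\log N)^2)$ probes.
\end{theorem}

The data structure is deterministic, and the bounds hold for every path and every query.
For $w\geq\log N$, the first bound is optimal by~\cite{PV10}.
The second improves $\log^2N$ to within a factor $O((\log\log N)^2)$ of the length of the answer.
The formal statement in Section~\ref{sec_upper} separates the length of the paths from the size of the graph, and has the following consequences.

\begin{corollary}\label{cor_app}
	For $w=\Theta(\log n)$, each of the following is possible with $O(\log n/\log\log n)$ probes per query.
	\begin{enumerate}[(a)]
		\item For any deterministic streaming algorithm with $(\log n)^{2-\Omega(1)}$ bits of memory, store an $n$-bit input in $n+1$ bits, and retrieve any input bit or the state after any prefix.
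		\item Store an $n$-bit array with $k$ ones in $\lceil\log\binom nk\rceil+1$ bits, and answer both rank and select.
		\item For any Markov chain with $\mathrm{poly}\,n$ states, possibly time-inhomogeneous, store an $n$-step trajectory of probability $p$ in $\log(1/p)+O(\log n)$ bits, and retrieve any of its states.
	\end{enumerate}
\end{corollary}

If more redundancy is allowed, the queries become faster.
We determine by how much.
\begin{theorem}[informal]\label{thm_tradeoff}
	Consider streaming algorithms that read $n$ symbols with $\ell$ bits of memory, where $\log n\leq\ell\leq w$.
	For redundancy $r\geq1$, let $L=\log\frac{n\ell}{r+\ell}$.
	If $L\geq\log^3\ell$, then the optimal time to retrieve a state, for the worst such algorithm, is
	\[
		\Theta\left(1+\frac{L}{\log(wL/\ell)}\right).
	\]
\end{theorem}
When a state fills a word, this is $\Theta(L/\log L)$, whereas \Pat's method gives $O(L)$.
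All results in this paper are in the cell-probe model.

\paragraph{Connections to nonnegative rank.}
Yu~\cite{Yu19} observed that a short nonnegative decomposition lets one store correlated variables separately: one stores which term is used, and the variables are independent given the term.
In an arbitrary graph, there is no smoothness from which to derive such a decomposition.
We show that the Markov property is enough.

\begin{theorem}\label{thm_regen}
	Let $V\geq2$, $1\leq M\leq V$ and $0<\epsilon\leq1/2$.
	Let $A$ be a stochastic matrix with at most $V$ states, in which all entries outside one column are at most $2/M$.
	Then for some positive integer $m=O(\log^2V\cdot\log(1/\epsilon))$,
	\[
		A^m=\alpha\beta+E,
	\]
	where $\alpha,\beta,E$ have entries in $[0,1]$, $\alpha$ has $O(mV/M)$ columns, and every row of $E$ sums to at most $\epsilon$.
\end{theorem}

Thus, within $m$ steps, the chain \emph{regenerates}: it forgets everything about its past except one of about $V/M$ labels.
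A disjoint union of $V/M$ cliques shows that this many labels can be necessary.
The chain need not be reversible, stationary or mixing.

\subsection{Organization of the paper}
Section~\ref{sec_prelim} sets up the model and our representation of data, and Section~\ref{sec_overview} outlines the construction.
Section~\ref{sec_upper} proves Theorems~\ref{thm_main} and~\ref{thm_regen}.
Section~\ref{sec_app} proves Corollary~\ref{cor_app} and Theorem~\ref{thm_tradeoff}.
Open questions are listed in Section~\ref{sec_concl}.

\section{Preliminaries and Notation}\label{sec_prelim}

\subsection{Notation}
We write $\log$ for the base-two logarithm, and $\|p-q\|$ for total variation distance.
In an acyclic graph, $x\prec y$ means that there is a nonempty path from $x$ to $y$.
We may assume that $N$ exceeds a large constant, and we fix
\[
	\Lambda=\lceil10\log N\rceil,\qquad \lambda=\log\Lambda,\qquad \epsilon=2^{-\Lambda},\qquad K=4\Lambda,\qquad D=\Lambda^2.
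\]

\subsection{The cell-probe model}
In the cell-probe model~\cite{Yao81}, the memory is a bit string divided into cells of $w$ bits, the last of which may be shorter.
A query algorithm is charged only for the cells it probes.
A \emph{read} fetches at most $w$ consecutive memory bits, and costs at most two probes.

At a given moment of a query, a string is \emph{available} if the algorithm knows its length, and can obtain any block of at most $w$ consecutive bits of it with at most one read.
Known strings are available, and so are substrings of available strings at known positions.
The concatenation of two available strings becomes available after one read, which fetches the first $w$ bits of the second string.

\subsection{Cube representation}
A \emph{cube} of dimension $a$ is a copy of $\{0,1\}^a$.
A \emph{family} $F$ is a finite disjoint union of cubes, and $|F|$ is its number of elements.
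Disjoint unions of families are families, and so are products, where we concatenate the strings.
An \emph{encoding} of a set $S$ is an injection from $S$ to a family $F$, and its \emph{loss} is $\ln(|F|/|S|)$.
Losses add under products and compositions.
The loss of a disjoint union is at most the largest loss of its parts.

An element of a family is \emph{open} if the algorithm knows which cube contains it, and its string is available.
When an element of a product is open, so are its coordinates.
A procedure for open elements can be run at the same cost no matter how the element became open.
Hence, when encodings are composed, their decoding costs \emph{add}.

Families play the role of the spillover representation of~\cite{Pat08}.
As in the dyadic decompositions of Knuth and Yao~\cite{KY76}, a few cubes describe a size to high precision.
We need two lemmas, which are proved in Appendix~\ref{app_cubes}.

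\begin{lemma}[packing]\label{lem_pack}
	A family with $J$ cubes has an encoding with at most $D$ cubes and loss at most $\epsilon$, which does not decrease the minimum dimension.
	Given an open codeword, its preimage can be opened with $O(1+(\log J)/w)$ reads.
\end{lemma}

\begin{lemma}[transfer]\label{lem_transfer}
	Let $F$ have $J$ cubes, all of dimension at least $b_0$.
	Let $|F'|\geq|F|$, and suppose that whenever $F'$ has a cube of dimension $b>b_0$, it also has one of dimension $b-1$.
	Then there is an injection $F\to F'$ under which the preimage of an open codeword can be opened with $O(1+(\log J)/w)$ reads.
\end{lemma}

\section{An Overview of the Construction}\label{sec_overview}
Suppose for this overview that $w=\Theta(\log N)$.
\Pat's construction stores $B$ evenly spaced vertices of the path in one word, and recurses on the pieces between them.
In a graph with $V$ vertices, this allows $B\approx w/\log V$.
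The tree is essentially binary for $V=N$, but it already has the desired depth for $V\leq2^{\sqrt w}$.
Our plan is to reduce the general case to graphs this small.

\paragraph{A square-root recursion.}
We reduce a query in a graph with $V$ vertices to two queries in graphs with about $\sqrt V$ vertices, in the manner of van Emde Boas~\cite{vEB75}.
The path is cut into \emph{hops}, each of which is confined to a small subgraph.
A second small graph records the coarse trajectory.
The reduction costs $O(\log\log N)$ probes.
Iterating it leaves $O(\sqrt w)$ queries in graphs with $2^{\sqrt w}$ vertices, each costing $O(\sqrt w/\log w)$ probes.

\paragraph{Hubs.}
The difficulty is the coarse graph.
Its vertices cannot be a sample of the original ones, since a wide graph may have no small set of vertices that meets all paths.
We use new vertices, called \emph{hubs}.
A uniformly random path is a Markov chain.
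The filling scheme of potential theory (see Rost~\cite{Ros71}) defines a hop that stays within $M\approx\sqrt V$ vertices until its last step, and ends at any given vertex other than the sink with probability $O(1/M)$.
By Theorem~\ref{thm_regen}, polylogarithmically many hops then have a transition matrix close to $\sum_h\alpha(x,h)\beta(h,y)$, with about $\sqrt V$ terms.
The terms are the hubs.

Converting probabilities into counts, we can rewrite each such stretch from $x$ to $y$ as a hub $h$, a string whose range depends only on $(x,h)$, and a string whose range depends only on $(h,y)$.
The two sides of a hub then interact only through its name.
So the rewritten input is a path in a graph on the hubs, whose edges carry long labels, and this graph has almost the same number of labeled paths as the original one.
A few extra hubs absorb the error $E$, so that every input is covered.

\paragraph{Why chains regenerate.}
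A future state has at most $\log V$ bits of entropy.
Hence, at a typical time, one more step reveals almost nothing about it.
This is the entropy method for random walks~\cite{KV83,BDKY15}.
A typical state therefore has nearly the same future as $\Omega(M)$ of its successors, and the typical states form $O(V/M)$ clusters with similar futures.
Applying the entropy argument again, at a longer time scale, shows that all futures in a cluster have a \emph{common} component.
This is the minorization condition behind the splitting constructions of Athreya and Ney~\cite{AN78} and Nummelin~\cite{Num78}, and it gives one rank-one term per cluster.

\section{Succinct Path Data Structure}\label{sec_upper}

\begin{restate}[Theorem~\ref{thm_main}]
	Let $G$ be a directed acyclic graph of size $N\geq4$, with $Z\geq 1$ paths from $s$ to $z$, each having at most $n$ edges.
	For all integers $w\geq1$ and $B\geq2$, there is a data structure that stores any such path in $\lceil\log Z+1/N\rceil$ bits, and answers every query with
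	\[
		O\left(1+\frac{\log n}{\log B}+(B+\log\log N)\cdot\frac{\log N\log\log N}{w}\right)
	\]
	probes.
\end{restate}

We may assume $n\leq N$.
The two informal bounds follow by taking $B=\lceil w^{1/3}\rceil+1$ and $B=2$, respectively.
The recursion is carried out on the following objects.

\begin{definition}
	A \emph{program} is a directed acyclic graph with a source $s$ and a sink $z\neq s$, such that
	\begin{itemize}
		\item every vertex lies on a path from $s$ to $z$, and any two vertices are joined by at most $D$ edges;
		\item every edge is a cube of dimension at least $K$, whose elements are its \emph{labels};
		\item every vertex $v$ has a real \emph{time} $\tau(v)$, which strictly increases along edges.
	\end{itemize}
	A \emph{labeled path} is a path with a label chosen for each edge.
	A \emph{run} is a labeled path from $s$ to $z$.
	The \emph{span} of a path from $x$ to $y$ is $\tau(y)-\tau(x)$.
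\end{definition}

Given a run and a cut, the \emph{crossing edge} is the edge on which the run enters the cut.
The \emph{window} consists of the crossing edge and its at most two neighbors on the run.
The \emph{depth} is
\[
	\delta=\log_B\frac{\spn(\text{run})}{\spn(\text{window})},
\]
except that $\delta=0$ if the crossing edge is the first or the last edge of the run.

Let $\kappa=1+B\lambda/w$ and $\Delta=\max\{w/B,100\lambda\}$.
An \emph{encoding of a program} is an encoding of its runs with at most $D$ cubes.
A \emph{search} is given an open codeword and a cut, and opens all labeled edges of the window.
The encoding has \emph{overhead} $T$ if every search takes at most $T+c_0\kappa\delta$ reads, where $c_0$ is an absolute constant fixed by the first lemma below.

\begin{lemma}\label{lem_small}
	Every program with at most $V\leq2^{\Delta}$ vertices has an encoding with loss at most $\epsilon V$ and overhead $O(\kappa)$.
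\end{lemma}

\begin{lemma}\label{lem_step}
	Let $2^{\Delta}<V\leq N$ and $V'=\Lambda^4\sqrt V$.
	Suppose that every program with at most $V'$ vertices has an encoding with loss at most $\epsilon V'^3$ and overhead $T$.
	Then every program with at most $V$ vertices has an encoding with loss at most $\epsilon V^3$ and overhead $2T+O(\lambda(1+(\log V)/w))$.
\end{lemma}

We first derive the theorem from these lemmas.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
	Delete the vertices that lie on no path from $s$ to $z$.
	Let $Z(x)$ be the number of paths from $x$ to $z$, and let $Q=N2^K/\epsilon$.
	If $Z<Q$, we store the index of the path, and a query reads all of its $O(\Lambda)$ bits.
	Assume $Z\geq Q$.

	\paragraph{From graphs to programs.}
	We divide the path into chunks.
	A chunk starting at $x$, where $Z(x)\geq Q$, continues to the first vertex $y$ with $Z(y)\leq Z(x)/Q$.
	If $Z(y)<Q$, it is extended all the way to $z$.
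	At most $NQ^2$ different chunks start at $x$.
	Indeed, there are at most $N$ choices for the edge $(v,y)$ entering $y$, at most $Z(x)/Z(v)<Q$ paths from $x$ to $v$, and at most $Q$ extensions.

	For each pair $(x,y)$, round the number of chunks from $x$ to $y$ up to a multiple of $2^K$.
	Its binary expansion gives $O(\Lambda)\leq D$ cubes, with dimensions between $K$ and $O(\Lambda)$.
	Make them the edges from $x$ to $y$, and assign distinct labeled edges to the chunks.
	Let $\tau(v)$ be the length of the longest path from $s$ to $v$ in $G$.
	After deleting unused vertices, we have a program in which $\delta\leq\log_Bn$ always holds.

	Give each labeled edge from $x$ to $y$ the weight $Z(y)/Z(x)\leq1/Q$.
	The chunks starting at $x$ have total weight $1$, and rounding adds at most $N2^K/Q=\epsilon$.
	The product of the weights along any run is $1/Z$.
	Hence there are at most $(1+\epsilon)^NZ$ runs.
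	A cut of $G$ restricts to a cut of the program.
	To answer the query, we search the program and read the $O(\Lambda)$-bit label of the crossing edge, which determines the entire chunk.

	\paragraph{Solving the recurrence.}
	Let $V_0=N$ and $V_{d+1}=\Lambda^4\sqrt{V_d}$, so that $\log V_d\leq2^{-d}\log N+8\lambda$.
	Let $d^*$ be the first index with $\log V_{d^*}\leq\Delta$.
	For $d<d^*$, we have $100\lambda\leq\Delta<\log V_d$, and therefore
	\[
		2^d\Delta<2^d\log V_d\leq2\log N.
	\]
	In particular, $d^*=O(\lambda)$ and $2^{d^*}=O(1+(\log N)/\Delta)$.
	Lemmas~\ref{lem_small} and~\ref{lem_step} give an encoding with loss at most $\epsilon N^3$ and overhead
	\[
		O\left(2^{d^*}\kappa+\sum_{d<d^*}2^d\lambda\left(1+\frac{\log V_d}{w}\right)\right)
		=O\left(\kappa+\frac{(\kappa+\lambda)\log N}{\Delta}+\frac{\lambda^2\log N}{w}\right).
	\]
	Since $1/\Delta\leq B/w$ and $\kappa/\Delta\leq2B/w$, this is $O(1+(B+\lambda)\lambda(\log N)/w)$.
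	Also, $\kappa\delta\leq\log_Bn+B\lambda(\log N)/w$.
	Both are within the claimed query time.

	\paragraph{The memory content.}
	We now have at most $D$ cubes, of total size at most $e^{2\epsilon N^3}Z$.
	Let $\mu=\lceil\log Z+1/N\rceil$, and pad every string shorter than $\mu-\Lambda$ to that length.
	The total size becomes at most $(e^{2\epsilon N^3}+4D\epsilon)Z\leq2^{1/N}Z\leq2^\mu$.
	By Kraft's inequality, the cubes can be given prefix-free headers that complete every string to exactly $\mu$ bits.
	The headers have at most $\Lambda$ bits, so reading the first $\Lambda$ bits of memory opens the codeword.
\end{proof}

\subsection{Small programs}
The base case is a version of \Pat's tree~\cite{Pat08}, balanced with respect to $\tau$.

\begin{proof}[Proof of Lemma~\ref{lem_small}]
	For every $x\prec y$, we encode the set $R(x,y)$ of labeled paths from $x$ to $y$.
	Given such a path, \emph{mark} its first edge, its last edge, and for each $j=1,\ldots,B-1$, the edge $(u,v)$ with
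	\[
		\tau(u)<\tau(x)+\tfrac jB(\tau(y)-\tau(x))\leq\tau(v).
	\]
	The unmarked edges form at most $B$ stretches, each with at most a $1/B$ fraction of the span.
	Replacing a stretch by another path with the same endpoints does not change the marked edges.
	Thus the labeled paths with a given list of marked edges form a product of the cubes of these edges and of one set $R(u,v)$ per stretch.
	We encode the sets $R(u,v)$ recursively, take the union over all lists, and apply Lemma~\ref{lem_pack}.
	The union has $(VD)^{O(B)}=2^{O(B\Delta)}$ cubes, so unpacking costs $O(1+B\Delta/w)=O(\kappa)$ reads.

	Number the vertices in topological order.
	The differences $v-u$ over all stretches sum to at most $y-x-1$.
	By induction, the loss for $R(x,y)$ is at most $\epsilon(y-x)\leq\epsilon V$.

	A search unpacks the codeword, which opens the marked edges and the codewords of all stretches.
	If the crossing edge is not marked, it recurses on the stretch that enters the cut.
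	Once the crossing edge is marked, each of its neighbors is either marked in this call or the previous one, or is the first or last edge of a stretch.
	In the latter case, one more unpacking opens it.

	If the crossing edge is unmarked at recursion level $d$, where the root has level $0$, then the whole window lies in the current subpath.
	This implies $d\leq\delta$.
	So there are at most $\delta+2$ calls, and the search takes $O(\kappa(1+\delta))$ reads.
\end{proof}

\subsection{Cutting a run into hops}\label{sec_hops}
This subsection and the next prove Lemma~\ref{lem_step}.
Fix a program with at most $V$ vertices, and let $M=\lceil\sqrt V\rceil$.
Since $V>\Lambda^{100}$, we have $M\leq V'\leq V^{0.55}$.

From now on, $Z(x)$ is the number of \emph{labeled} paths from $x$ to $z$.
Every edge has at least $2^K$ labels, so
\begin{equation}\label{eqn_drop}
	x\prec y\quad\Longrightarrow\quad Z(x)\geq2^KZ(y).
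\end{equation}
By a \emph{random walk from $x$}, we mean a uniformly random labeled path from $x$ to $z$.
It begins with any given labeled path from $x$ to $y$ with probability $Z(y)/Z(x)$, and it then continues as a random walk from $y$.

A \emph{hop} from $x\neq z$ is a nonempty initial segment of a labeled path from $x$ to $z$, determined by one of two rules.
\begin{itemize}
	\item A \emph{reach hop} ends at the first vertex $y$ such that either $y=z$, or at least $M$ vertices $u$ satisfy $x\preceq u\preceq y$.
	\item A \emph{filling hop} takes the first $k$ bits $\rho$ of its first label, and ends at the first vertex after $x$ that lies outside a set $S_{x,\rho}$.
\end{itemize}
Hops from $z$ are empty.
The sets $S_{x,\rho}$ are given by the next claim, where $2^k$ is the least power of two that is at least $6M\ln V$.
Note that $k\leq K$.

\begin{claim}\label{cl_fill}
	For every $x\neq z$, there are sets $S_{x,\rho}$ for $\rho\in\{0,1\}^k$, each with at most $M$ vertices and not containing $z$, such that the filling hop of a random walk from $x$ ends at any given $y\neq z$ with probability at most $2/M$.
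\end{claim}
\begin{proof}
	We first build a random set $S$, considering the vertices $v\neq z$ with $x\prec v$ in topological order.
	Let $f(v)$ be the probability, over the walk and the earlier choices, that the walk visits $v$ and all its vertices strictly between $x$ and $v$ are in $S$.
	If $f(v)>1/M$, put $v$ in $S$ independently with probability $1-1/(Mf(v))$.
	Otherwise, leave it out.
	The hop defined by $S$ ends at $v$ with probability $\min\{f(v),1/M\}$.
	These events are disjoint, so at most $M$ vertices have $f(v)>1/M$, and $|S|\leq M$ always holds.

	Let the sets $S_{x,\rho}$ be independent copies of $S$.
	For fixed $y\neq z$, the probability of ending at $y$ given $S_{x,\rho}$ is a random variable in $[0,1]$ with mean at most $1/M$.
	By the Chernoff bound, its average over $\rho$ exceeds $2/M$ with probability at most $e^{-2^k/(3M)}\leq V^{-2}$.
	So some choice of the sets works for all $y$.
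	Finally, in a random walk, $\rho$ is uniform and independent of the sequence of vertices.
\end{proof}

A \emph{round} is a reach hop followed by a filling hop.
Let $A(x,y)$ be the probability that the first round of a random walk from $x$ ends at $y$.
Then $A$ is stochastic, $A(z,z)=1$, and $A(x,y)\leq2/M$ for all $y\neq z$.
Apply Theorem~\ref{thm_regen} to $A$, obtaining $m=O(\Lambda^3)$.

When a family is attached to an ordered pair $(x,y)$, we define its \emph{mass} as its size times $Z(y)/Z(x)$.
Masses multiply when we take the product of families attached to $(x,y)$ and $(y,y')$.
Let $\sigma=\epsilon V^{1.7}$.

\begin{claim}\label{cl_rounds}
	For $1\leq i\leq m+1$, the labeled paths from $x$ to $y$ that consist of $i$ rounds have an encoding in a family $F_i(x,y)$ with at most $D$ cubes, such that
	\begin{enumerate}[(a)]
		\item $F_i(x,y)$ has mass at most $e^\sigma A^i(x,y)$;
		\item if $x\neq z$, all its cubes have dimension at least $K$;
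		\item given an open codeword, one can select a hop, either by its index or as the hop that enters a given cut, and open its first edge, its last edge and the codeword of its core, with $O(\lambda(1+(\log V)/w))$ reads.
	\end{enumerate}
	Here the \emph{core} of a hop is the part strictly between its first and last edges.
	A nonempty core is encoded as a run of a subprogram, with overhead $T$.
\end{claim}
\begin{proof}
	Consider the hops of one type between two given vertices, the first being $x\neq z$.
	Classify them by their first edge, their last edge, and $\rho$ in the case of a filling hop.
	In a class with a nonempty core from $u$ to $v$, the core ranges over all runs of a subprogram with at most $M$ vertices.
	For a filling hop, this subprogram consists of the paths from $u$ to $v$ inside $S_{x,\rho}$.
	For a reach hop, it consists of all paths from $u$ to $v$: the hop did not stop at $v$, so fewer than $M$ vertices lie between $x$ and $v$, and none of them would stop it.

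	Each class is therefore a product of the free label bits of its end edges and a set of cores.
	We encode the cores by the hypothesis of Lemma~\ref{lem_step}, take the union over all classes, and pack.
	The loss is at most $\epsilon V^{1.65}+\epsilon$.
	The cubes of a reach hop contain a complete label, so their dimensions are at least $K$.
	An empty hop is encoded by one cube of dimension $0$.

	To encode a sequence of hops, split it into two halves.
	Take the union, over the middle vertex, of the product of the encodings of the two halves, and pack.
	With at most $2m+2$ hops, the total loss is at most $(2m+2)(\epsilon V^{1.65}+2\epsilon)\leq\sigma$.
	The encoded set has exactly $A^i(x,y)Z(x)/Z(y)$ elements, which gives (a).
	Item (b) holds because the first hop is a nonempty reach hop.

	For (c), descend the $O(\log m)=O(\lambda)$ levels of this binary tree, testing whether the middle vertex is in the cut if necessary.
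	Every family that we packed has $V^{O(1)}$ cubes.
\end{proof}

\subsection{Combining the hops through hubs}\label{sec_hubs}

We parse a run as follows, starting at $y=s$.
If the next $m+1$ rounds end at $z$, they form the \emph{tail}, and we stop.
Otherwise, the first of these rounds is a \emph{buffer}, the other $m$ form a \emph{gap}, and we repeat from the end of the gap.
Buffers, gaps and the tail are all nonempty.
Each gap will be routed through a hub.

\begin{claim}\label{cl_hubs}
	There are a set $\cH$ of at most $V'-2$ hubs and numbers $\alpha(x,h),\beta(h,y)\in[0,1]$, defined for $h\in\cH$ and $x,y\neq z$, such that
	\begin{enumerate}[(a)]
		\item if $\alpha(x,h)\beta(h,y)>0$, then $x\prec y$;
		\item if $A^m(x,y)>0$, then $\sum_h\alpha(x,h)\beta(h,y)\geq A^m(x,y)+2\epsilon D$;
		\item $\sum_h\alpha(x,h)\beta(h,y)\leq A^m(x,y)+\epsilon V^{0.6}$.
	\end{enumerate}
\end{claim}
\begin{proof}
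	Theorem~\ref{thm_regen} gives $O(\Lambda^3\sqrt V)$ hubs for which the sum lies between $A^m(x,y)-\epsilon$ and $A^m(x,y)$.
	They satisfy (a), since rounds from $x\neq z$ are nonempty.

	If $A^m(x,y)>0$ and $y\neq z$, then the first reach hop shows that at least $M$ vertices $u$ satisfy $x\preceq u\prec y$.
	By random sampling, as in~\cite{UY91}, some set of $O((V/M)\log V)$ vertices contains such a $u$ for all these pairs.
	For each $u$ in this set, add a hub $h$ with $\alpha(x,h)=3\epsilon D$ for $x\preceq u$, with $\beta(h,y)=1$ for $u\prec y$, and with zeros elsewhere.
	This preserves (a) and gives (b).
	Item (c) follows from $3D|\cH|\leq V^{0.6}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_step}]
	Let $X_h=\{x:\alpha(x,h)>0\}$ and $Y_h=\{y:\beta(h,y)>0\}$, and discard the hubs for which either set is empty.
	Every vertex of $X_h$ precedes every vertex of $Y_h$.
	So we can choose a time $\tau(h)$ strictly between the times in $X_h$ and those in $Y_h$.
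	Set $Z(h)=2^{K/2}\max_{y\in Y_h}Z(y)$, which extends the notion of mass to hubs.
	By~\eqref{eqn_drop},
	\begin{equation}\label{eqn_hub}
		Z(h)/Z(x)\leq\epsilon^2\quad\text{and}\quad Z(y)/Z(h)\leq\epsilon^2\qquad\text{for all }x\in X_h,\ y\in Y_h.
	\end{equation}

	\paragraph{Routing a gap through a hub.}
	For $x\in X_h$, we define a family $\In(x,h)$ attached to $(x,h)$.
	By~\eqref{eqn_hub}, there is an integer $a\geq0$ such that a cube of dimension $a$ has mass in $(\epsilon/8,\epsilon/4]$.
	Round $e^\sigma\alpha(x,h)$ up to an integer multiple of this mass.
	The multiplier is a positive integer of size $O(1/\epsilon)$, so it can be written as $\sum_{j=0}^{j^*}d_j2^j$ with all $d_j\in\{1,2\}$ and $j^*=O(\Lambda)$.
	Let $\In(x,h)$ have $d_j$ cubes of dimension $a+j$ for each $j$.
	For $y\in Y_h$, define $\Out(h,y)$ in the same way from $\beta(h,y)$.
	All other families $\In$ and $\Out$ are empty.
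	Let
	\[
		\Gamma(x,y)=\bigsqcup_{h\in\cH}\In(x,h)\times\Out(h,y).
	\]

	Fix $x,y\neq z$ with $A^m(x,y)>0$, and let $b_0$ be the least dimension for which a cube attached to $(x,y)$ has mass at least $\epsilon$.
	By~\eqref{eqn_drop}, this mass is less than $2\epsilon$.
	Pad the cubes of $F_m(x,y)$ to dimension at least $b_0$.
	The resulting mass is at most $e^\sigma A^m(x,y)+2\epsilon D$, which by Claim~\ref{cl_hubs}(b) is at most the mass of $\Gamma(x,y)$.

	Next, consider a cube of $\Gamma(x,y)$ of dimension $b>b_0$.
	Its mass is at least $2\epsilon$, and its $\Out$ factor has mass at most $2$.
	Its $\In$ factor thus has mass at least $\epsilon$, and is not a smallest cube of its family.
	That family also has a cube of the next lower dimension, so $\Gamma(x,y)$ has a cube of dimension $b-1$.
	Lemma~\ref{lem_transfer} now gives an injection from $F_m(x,y)$ to $\Gamma(x,y)$, which is inverted with $O(1+\lambda/w)$ reads.

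	\paragraph{The hub program.}
	Its vertices are $s$, $z$ and the hubs.
	By convention, $\Out(s,s)$ is one cube of dimension $0$, and $\Out(s,y)$ is empty for $y\neq s$.
	For $g\in\{s\}\cup\cH$ and $h\in\cH$, we pack the families
	\[
		\bigsqcup_{y,x\neq z}\Out(g,y)\times F_1(y,x)\times\In(x,h)
		\qquad\text{and}\qquad
		\bigsqcup_{y\neq z}\Out(g,y)\times F_{m+1}(y,z),
	\]
	each of which has $V^{O(1)}$ cubes.
	The resulting cubes are the edges from $g$ to $h$ and from $g$ to $z$, respectively.
	They have dimension at least $K$ by Claim~\ref{cl_rounds}(b), and $\tau$ strictly increases along them.
	After deleting the hubs that lie on no path from $s$ to $z$, we have a program with at most $V'$ vertices.

	To encode a run, we parse it, encode the pieces by Claim~\ref{cl_rounds}, and map each gap into $\Gamma$.
	We then attach the $\In$ part of each gap to the preceding buffer, and its $\Out$ part to the following buffer or tail.
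	This maps runs injectively to runs of the hub program, which we encode by the hypothesis of the lemma.

	\paragraph{The loss.}
	By Claim~\ref{cl_hubs}(c), for all $x,y\neq z$ the mass of $\Gamma(x,y)$ is at most
	\[
		\sum_h(e^\sigma\alpha(x,h)+\epsilon)(\beta(h,y)+\epsilon)\leq e^\sigma A^m(x,y)+3\epsilon V^{0.6}.
	\]
	Its sum over $y\neq z$ is at most $e^\sigma(1-A^m(x,z))+\sigma$.
	Before packing, a run of the hub program is exactly a sequence of \emph{steps} starting at $s$.
	A step from $y$ is either an element of some $F_1(y,x)\times\Gamma(x,y')$, which leads to $y'$, or an element of $F_{m+1}(y,z)$, which ends the sequence.
	Since $\sum_{x\neq z}A(y,x)(1-A^m(x,z))=1-A^{m+1}(y,z)$, the steps from $y$ have total mass at most
	\[
		\sum_{x\neq z}e^\sigma A(y,x)\left(e^\sigma(1-A^m(x,z))+\sigma\right)+e^\sigma A^{m+1}(y,z)\leq e^{2\sigma}+\sigma e^\sigma\leq e^{3\sigma}.
	\]
	Every step advances in the order $\prec$, so a sequence has at most $V$ steps.
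	Each complete sequence has mass $1/Z(s)$.
	Hence there are at most $e^{3\sigma V}Z(s)$ sequences.
	Packing the edges multiplies this number by at most $e^{\epsilon V}$.
	The total loss is at most
	\[
		3\sigma V+\epsilon V+\epsilon V'^3\leq\epsilon V^3.
	\]

	\paragraph{The search.}
	Given a cut $C$, let $C'=\{z\}\cup\{h:X_h\cap C\neq\emptyset\}$.
	For $x\in X_h$ and $y\in Y_h$,
	\begin{equation}\label{eqn_cut}
		x\in C\ \Longrightarrow\ h\in C'\ \Longrightarrow\ y\in C.
	\end{equation}
	It follows that $C'$ is a cut of the hub program.
	We search the hub program for $C'$, and unpack the edges of the resulting \emph{hub window}.
	Let its crossing edge go from $g$ to $h$.
	By~\eqref{eqn_cut}, the gap routed through $g$ starts outside $C$, and the gap routed through $h$ ends inside $C$, whenever these gaps exist.
	So the crossing edge of the original run lies in one of these gaps, or in the buffer or tail carried by the edge from $g$ to $h$.

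	The hub window provides both endpoints and both halves of each of the two gaps.
	We concatenate the halves and invert the injection into $\Gamma$, which opens the codewords of the gaps.
	The hub window also provides the buffer or tail on the far side of each gap.
	These pieces are nonempty, so the whole window of the original run lies in the at most five pieces that are now open.

	Using Claim~\ref{cl_rounds}(c), we find the hop that contains the crossing edge, and open the end edges of this hop and of the adjacent hops.
	If the core of this hop is empty, we are done.
	Otherwise, one search in the core suffices:
	\begin{itemize}
		\item if the crossing edge is in the core, we search with $C$ restricted to the core's subprogram;
		\item if it is the first edge of the hop, we search with the cut that omits only the source of the subprogram, which opens the first edge of the core;
		\item if it is the last edge of the hop, we search with the cut that contains only the sink of the subprogram.
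	\end{itemize}

	Let $\delta'$ be the depth of the search in the hub program, and $\delta''$ the depth of the search in the core, or $0$ if there is none.
	The total number of reads is at most
	\[
		2T+O(\lambda(1+(\log V)/w))+c_0\kappa(\delta'+\delta''),
	\]
	so it remains to show $\delta'+\delta''\leq\delta$.
	If the crossing edge is the first or last edge of the run, then by~\eqref{eqn_cut} the same holds in the hub program.
	It is also an end edge of its hop, and so $\delta'=\delta''=0$.

	Otherwise, note that the time interval of the hub window contains all the opened pieces, and that $\delta''>0$ only if the window in the core equals the window of the original run.
	Therefore
	\[
		\delta'\leq\log_B\frac{\spn(\text{run})}{\spn(\text{hub window})},\qquad
		\delta''\leq\log_B\frac{\spn(\text{hub window})}{\spn(\text{window})},
	\]
	and their sum is at most $\delta$.
\end{proof}

\subsection{Decomposing powers of a stochastic matrix}\label{sec_regen}

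\begin{proof}[Proof of Theorem~\ref{thm_regen}]
	Let $q=\lceil4096\log V\rceil$ and $m_0=q^2$.
	We first decompose a constant fraction of every row of $A^{m_0}$.
	Write $A^j_v$ for row $v$ of $A^j$.
	For $0\leq i<m_0$, let $b=b(i)$ be the least multiple of $q$ larger than $i$, and define
	\[
		d_1(i,v)=\E_{u\sim A_v}\left\|A^{b-i-1}_u-A^{b-i}_v\right\|,\qquad
		d_2(i,v)=\E_{u\sim A^{b-i}_v}\left\|A^{m_0-b}_u-A^{m_0-i}_v\right\|.
	\]
	Call a state $v$ \emph{$i$-stable} if both quantities are at most $1/16$.

	\paragraph{Stable states are common.}
	Let $X_0=x,X_1,\ldots,X_{m_0}$ be the chain started at $x$.
	By the Markov property,
	\begin{align*}
		I(X_{i+1};X_b\mid X_i)&=H(X_b\mid X_i)-H(X_b\mid X_{i+1}),\\
		I(X_b;X_{m_0}\mid X_i)&\leq H(X_{m_0}\mid X_{b-q})-H(X_{m_0}\mid X_b).
	\end{align*}
	The first right-hand side telescopes over the $q$ values of $i$ with a given $b$.
	The second telescopes over the $q$ values of $b$.
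	So for uniformly random $i$, both have average at most $(\log V)/q\leq1/4096$.
	By Pinsker's and Jensen's inequalities, $d_1(i,X_i)$ and $d_2(i,X_i)$ each have expectation at most $1/64$.
	By Markov's inequality, $X_i$ is $i$-stable with probability at least $1/2$.
	For each $x$, fix an index $i(x)$ for which this probability is at least $1/2$.

	\paragraph{Stable states form few clusters.}
	Fix $i$.
	Choose a maximal set of $i$-stable states, called \emph{centers}, whose rows in $A^{b-i}$ have pairwise distances greater than $1/4$.
	Assign each $i$-stable state $v$ to a center $c$ with $\|A^{b-i}_v-A^{b-i}_c\|\leq1/4$.
	For a center $c$, let
	\[
		U_c=\left\{u:\left\|A^{b-i-1}_u-A^{b-i}_c\right\|\leq1/8\right\}.
	\]
	These sets are disjoint by the triangle inequality, and $A_c(U_c)\geq1/2$ because $d_1(i,c)\leq1/16$.
	At most one of them contains the state of the exceptional column.
	Each of the others has at least $M/4$ states.
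	Hence there are at most $4V/M+1$ centers.

	\paragraph{Each cluster has a common component.}
	For a center $c$ and a state $y$, let $\theta_c(y)$ be a median of $A^{m_0-b}(u,y)$ for $u\sim A^{b-i}_c$.
	If $v$ is assigned to $c$, then the event $A^{m_0-b}(u,y)\geq\theta_c(y)$ has probability at least $1/2-1/4$ for $u\sim A^{b-i}_v$.
	Thus
	\begin{equation}\label{eqn_minor}
		A^{m_0-i}(v,y)\geq\theta_c(y)/4\qquad\text{for all $y$ and all $v$ assigned to $c$}.
	\end{equation}
	On the other hand, $A^{m_0-b}(u,y)\leq\theta_c(y)$ with probability at least $1/2$ for $u\sim A^{b-i}_c$, so
	\[
		\E_{u\sim A^{b-i}_c}\max\left\{0,A^{m_0-i}(c,y)-A^{m_0-b}(u,y)\right\}\geq\tfrac12\left(A^{m_0-i}(c,y)-\theta_c(y)\right).
	\]
	The left-hand sides sum over $y$ to $d_2(i,c)\leq1/16$.
	Therefore $\sum_y\theta_c(y)\geq7/8$.

	Let $\beta_0$ have one row for each index $i$ and each of its centers $c$, equal to $\theta_c$ normalized to a distribution.
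	Let $\alpha_0(x,(i,c))$ be $\frac7{32}\Pr[X_i\text{ is assigned to }c\mid X_0=x]$ if $i=i(x)$, and $0$ otherwise.
	By~\eqref{eqn_minor}, the matrix $R=A^{m_0}-\alpha_0\beta_0$ is nonnegative.
	Its row sums are at most $1-7/64<0.9$.

	\paragraph{Amplification.}
	Let $k=\lceil7\log(1/\epsilon)\rceil$ and $m=km_0$.
	By telescoping,
	\[
		A^m=\sum_{j=0}^{k-1}\left(R^j\alpha_0\right)\left(\beta_0A^{(k-1-j)m_0}\right)+R^k.
	\]
	All factors are nonnegative, with row sums at most $1$.
	The sum is a product $\alpha\beta$ of inner dimension at most $km_0(4V/M+1)=O(mV/M)$.
	The row sums of $E=R^k$ are at most $0.9^k\leq\epsilon$.
\end{proof}

\section{Applications and the Optimal Tradeoff}\label{sec_app}

An \emph{$\ell$-bit streaming algorithm} has at most $2^\ell$ states, an alphabet $\Sigma$ of at most $2^\ell$ symbols, and deterministic transitions that may depend on the position.
On input $x\in\Sigma^n$, query $i$ asks for $x_i$ and the state after reading it.
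The graph of the algorithm has one layer of states per position, one edge per state and symbol, and an edge from each final state to the sink.
It has $|\Sigma|^n$ paths and $\log N=O(\ell+\log n)$, and each query is a cut between two layers.
A data structure has \emph{redundancy} $r$ if it uses $\lceil n\log|\Sigma|\rceil+r$ bits.

\begin{proof}[Proof of Corollary~\ref{cor_app}]
	For (a), let the memory be $(\log n)^{2-\gamma}$ bits with $0<\gamma\leq1$, and apply Theorem~\ref{thm_main} with $B=\lceil(\log n)^{\gamma/2}\rceil$.

	For (b), take the vertices $(i,j)$, meaning that the first $i$ bits contain $j$ ones, with source $(0,0)$ and sink $(n,k)$.
	Rank is a threshold on $i$, and select is a threshold on $j$, or on $i-j$ for zeros.
	All of these are cuts.

	For (c), let there be $S$ states, and treat the initial distribution as a transition from a fixed start.
	Give a transition of probability $p'$ the cost $-\log\max\{p',1/(nS)\}$, rounded up to a multiple of $1/n$.
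	The sum of $2^{-\text{cost}}$ over the transitions from any state is at most $1+1/n$.
	Hence $O(2^c)$ trajectories have total cost at most $c$.
	We store the total cost of the input, rounded up to an integer $c\leq\log(1/p)+O(1)$, in $O(\log n)$ bits.
	We then apply Theorem~\ref{thm_main} to the graph of triples (time, state, cost so far) with cost at most $c$, which has polynomial size.
\end{proof}

\begin{restate}[Theorem~\ref{thm_tradeoff}]
	Let $n$ be sufficiently large, let $\ell,w,r$ be integers with $\log n\leq\ell\leq w$ and $r\geq1$, and suppose that $L=\log\frac{n\ell}{r+\ell}\geq\log^3\ell$.
	Every $\ell$-bit streaming algorithm has a data structure with redundancy at most $r$ and query time $O(1+L/\log(wL/\ell))$.
	For some $\ell$-bit streaming algorithm, every deterministic data structure with redundancy $r$ has query time $\Omega(1+L/\log(wL/\ell))$.
\end{restate}

\begin{proof}
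	Let $\xi=wL/\ell$, so that $\xi\geq L\geq\log^3\ell$.

	\paragraph{Upper bound.}
	Divide the input evenly into $\max\{1,\lfloor r/(\ell+2)\rfloor\}$ blocks, each of length $O(2^L)$.
	Store the starting state of every block but the first.
	Encode each block, given its starting state, by Theorem~\ref{thm_main} with $B=\lceil\xi^{1/3}\rceil$.
	The length of this encoding does not depend on the starting state, and the total redundancy is at most $r$.
	Since $\log N=O(\ell)$ and $\log\log N=O(B)$, the last term in the query time is $O(B^2\ell/w)=O(L/\xi^{1/3})$.
	So the query time is $O(1+L/\log\xi)$.

	\paragraph{Lower bound.}
	We apply the probe elimination method of~\cite{PV10} to a different problem.
	Let $d=\lfloor L/20\rfloor$ and $g=\lfloor\ell/(d+1)\rfloor$.
	Since $L\leq\log n\leq\ell$, we have $g\geq8$.
	Take $\Sigma=\{0,1\}^g$.
	A prefix of the input lists, in preorder, the node labels of $k_0=\lfloor n/2^{d+1}\rfloor$ complete binary trees of depth $d$.
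	The state holds the labels of the current node and its ancestors, which fit in $\ell$ bits.
	Note that $k_0g\geq n\ell2^{-L}\geq r$.

	Fix a data structure with query time $t\geq1$, and let the input be uniform.
	We maintain a function $P$ of the input, with $H(P)\leq p$, that determines the addresses and contents of a set of \emph{published} cells.
	Initially no cell is published, and $p=0$.
	Choose a level of the forest with $k$ nodes, where $kg\geq8(r+p)$.
	Let $Q_0$ be the queries at the leftmost leaves below these nodes.
	We claim that the query at a uniformly random leaf, with probability at least $1/2$, probes an unpublished cell that $Q_0$ also probes.

	Fix an offset, and consider the leaf at this offset below each of the $k$ nodes.
	Let $S$ be the set of these leaves that probe no such cell, and let $Y=(P,S)$, so that $H(Y)\leq p+k$.
	Let $W_0$ list the contents of the unpublished cells probed by $Q_0$, in order of first access, and define $W_1$ likewise for $S$.
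	Given $Y$, simulating the queries reveals where each list ends and which cells it describes.
	So each list has conditional entropy at most its expected length.
	The two lists and the remaining cells partition the $ng+r$ bits of memory, which determine the input.
	Hence
	\[
		ng-H(Y)\leq ng+r-I(W_0;W_1\mid Y).
	\]
	Let $W$ be the labels of the chosen nodes above the leaves in $S$.
	Given $Y$, either list determines $W$, so $I(W_0;W_1\mid Y)\geq H(W\mid Y)$.
	The labels of all $k$ nodes are uniform, so
	\[
		kg\leq H(Y)+H(W\mid Y)+g(k-\E|S|).
	\]
	Together these give $g\E|S|\leq r+2p+2k\leq kg/2$.
	Averaging over the offset proves the claim.

	Now append $W_0$ to $P$, publishing its cells.
	This increases $p$ by at most $ktw$, and decreases the expected number of unpublished cells probed by a random leaf by at least $1/2$.
	We can start at level $3$, where $k=8k_0$, and repeat after every $\lceil\log(1+8tw/g)\rceil$ levels.
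	Thus
	\[
		2t\geq\frac{d-3}{\lceil\log(1+8tw/g)\rceil}.
	\]
	If $t\leq L$, then $tw/g=O(L^2w/\ell)=O(\xi^2)$.
	So in all cases $t=\Omega(L/\log\xi)$.
\end{proof}

\section{Discussion and Open Questions}\label{sec_concl}
Our bit-probe bound exceeds the length of an answer by a factor $(\log\log N)^2$.
One factor $\log\log N$ is the depth of the square-root recursion, and the other comes from the binary search among the hops of a gap.
We do not know whether $O(\log N)$ bit probes suffice for every graph.
Similar overheads are the reason for the assumption $L\geq\log^3\ell$ in Theorem~\ref{thm_tradeoff}.
Removing it may require a version of Theorem~\ref{thm_regen} with far fewer steps and a somewhat larger rank.

The hubs, the filling sets and the injections are hard-wired into the query algorithm, and we have not addressed the cost of computing with them.
It would be interesting to find a word RAM implementation whose tables are much smaller than the graph, when the graph has a short description.

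Finally, \Pat's method also applies to computations arranged in a tree, where each label is a function of the labels of its children.
Regeneration uses the linear order of a path in an essential way.
With constant redundancy and labels and cells of $\Theta(\log n)$ bits, can the label of any node of such a tree always be retrieved in $o(\log n)$ probes?

\appendix
\section{Proofs of Lemmas~\ref{lem_pack} and~\ref{lem_transfer}}\label{app_cubes}

\begin{proof}[Proof of Lemma~\ref{lem_pack}]
	If $J\leq D$, there is nothing to do.
	Otherwise, let $a$ be the largest dimension, and pad every string shorter than $a-\Lambda-2\lceil\log J\rceil$ to that length.
	This multiplies the size of the family by at most $1+\epsilon/J$.
	For each remaining dimension, split the cubes into groups according to the binary expansion of their number.
	Merge each group of $2^i$ cubes into one cube, by prepending an $i$-bit header.
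	The number of cubes is now at most
	\[
		(\Lambda+2\log J+3)(\log J+1)\leq J^{3/4},
	\]
	because $J>\Lambda^2$ and $\Lambda$ is large.

	Repeat until at most $D$ cubes remain.
	The losses $\epsilon/J$ of the successive passes sum to at most $\epsilon$.
	The headers form a prefix of the final string, of length at most $\sum_{i\geq0}(3/4)^i\log J=4\log J$.
	Reading this prefix identifies the original cube and the position of the original string.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_transfer}]
	Let $j=\lceil\log J\rceil+1$.
	A \emph{piece} is the set of strings in one cube of $F$ that have a given prefix.
	Initially the pieces are the cubes of $F$.
	We process the cubes of $F'$ in order of non-increasing dimension, and maintain that the unplaced pieces have total size at most that of the unprocessed cubes.

	To process a cube of dimension $b$, first split all larger pieces into pieces of dimension $b$.
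	Call a piece \emph{small} if its dimension is less than $b-j$.
	All pieces created by splitting have dimension at least $b$, so the small pieces are whole cubes of $F$, and their total size is less than $J2^{b-j}\leq2^{b-1}$.
	Place the other pieces into the current cube consecutively, largest first, until the cube is full or they run out.
	Since all sizes are powers of two, each placed piece occupies exactly the strings with some prefix of length at most $j$.

	If the cube becomes full, the invariant is preserved.
	Otherwise, only small pieces remain.
	If there is one, then $b>b_0$, so $F'$ has an unprocessed cube of dimension $b-1$, and the invariant is again preserved.
	Thus all pieces are eventually placed.

	To invert the map, read the first $j$ bits of the codeword, which identify the piece.
	The original string is the known prefix of this piece, followed by a suffix of the codeword.
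\end{proof}

\end{document}
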